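\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\ol}{\overline}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
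\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Soap bubbles and Serrin's problem in a half-space]{Soap bubbles and Serrin's problem in a half-space: \\ symmetry via integral inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected surface of constant non-zero mean curvature, properly embedded in $\RR^3$ and contained in a half-space, lies in a slab and is a symmetric bigraph over a plane. Nothing is assumed on its topology, curvature or area growth. The same symmetry holds for unbounded solutions of Serrin's overdetermined problem. In any dimension, we obtain rotational symmetry for both problems whenever the convex hull contains no three-dimensional affine subspace. The proofs rest on an integral form of the reflection principle that is common to the two problems.
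\end{abstract}

\keywords{Alexandrov Soap Bubble Theorem, Serrin's overdetermined problem, constant mean curvature, half-space theorem, unbounded domains, integral inequalities}
\subjclass{Primary 53A10, 35N25; Secondary 35B06, 35B53}

\maketitle

\raggedbottom

\section{Introduction}

Two classical theorems single out the ball among the bounded domains $\Om\subset\RR^N$ with smooth boundary $\Ga$. By the Soap Bubble Theorem of A.~D.~Alexandrov \cite{Al}, $\Om$ is a ball if the mean curvature $H$ of $\Ga$ is constant. By J.~Serrin's theorem \cite{Se}, $\Om$ is a ball if, for some constant $R>0$, one can solve
\begin{eqnarray}
\label{serrin1}
&\De u=N \ \mbox{ and } \ u<0 \ \mbox{ in } \ \Om, \quad u=0 \ \mbox{ on } \ \Ga, \\
\label{serrin2}
&u_\nu=R \ \mbox{ on } \ \Ga,
\end{eqnarray}
where $\nu$ is the outward unit normal.

Each theorem has two well-known proofs. One moves a plane across $\Om$ until the reflected cap touches $\Ga$. The other, due to H.~F.~Weinberger \cite{We} and R.~C.~Reilly \cite{Re}, proceeds by integration. R.~Magnanini and G.~Poggesi \cite{MP} cast the second proof into two parallel identities, in which the integral of a non-negative deficit is controlled by the deviation of $u_\nu$, or of $H$, from a constant. Those identities have led to a precise theory of stability for bounded domains; see \cite{GP} for a recent account.

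In this paper we ask what is left of the two theorems when $\Om$ is {\it unbounded}. There are then many solutions besides the ball: Delaunay's unduloids, the doubly periodic surfaces of H.~B.~Lawson \cite{La}, the surfaces of N.~Kapouleas \cite{Ka} and, for \eqref{serrin1}-\eqref{serrin2}, the periodic domains of M.~M.~Fall, I.~A.~Minlend and T.~Weth \cite{FMW}. The least that the reflection principle needs is a plane from which to start, that is, a half-space containing $\Om$. The natural question is whether that is enough:
\begin{center}
{\it if $\Om\subset\RR^3$ lies in a half-space, must it have a plane of symmetry?}
\end{center}

For minimal surfaces, the corresponding statement is the half-space theorem of D.~Hoffman and W.~H.~Meeks \cite{HM}. For $H\neq0$, N.~Korevaar, R.~Kusner and B.~Solomon \cite{KKS} obtained symmetry for surfaces contained in a cylinder and for surfaces of finite topology, whose ends are cylindrically bounded by a result of Meeks \cite{Me}. For surfaces of bounded curvature, Meeks and G.~Tinaglia \cite{MT} found symmetric surfaces among the limits of translates. The question for an arbitrary properly embedded surface in a slab was raised by A.~Ros and H.~Rosenberg \cite{RR}. The half-space version, and its analog for overdetermined problems, are discussed by Ros and P.~Sicbaldi \cite{RS}, who obtained results of this kind for planar domains. To the best of our knowledge, in $\RR^3$ the question has remained open for both problems, even for slabs.

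Neither classical proof applies. A moving plane may be unable to start, since the curvature may be unbounded, and the first contact may occur at infinity. On the other hand, the deficit in the identities of \cite{MP} vanishes only for balls.

We answer the question in the affirmative. Our main result, Theorem \ref{thm:half-space}, is the following.

\smallskip
{\it A connected, properly embedded surface of constant non-zero mean curvature that is contained in a half-space of $\RR^3$ lies in a slab, is symmetric about a plane parallel to that slab, and is a graph on either side of that plane.}
\smallskip

The same holds for Serrin's problem, with no growth assumption on $u$. More generally, in Theorems \ref{thm:serrin} and \ref{thm:SBT} we prove for both problems and every $N\ge3$ that, if
\begin{equation}
\label{hull}
\mbox{the closed convex hull of $\Om$ contains no three-dimensional affine subspace,}
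\end{equation}
then, after a rigid motion,
\begin{equation}
\label{form}
\Om=\{(x_1,x_2)\in\RR^k\times\RR^{N-k}:\ |x_2|<\ell(x_1)\}
\end{equation}
for some $k\in\{0,1,2\}$ and some bounded function $\ell\ge0$. For $k=0$, \eqref{form} is a ball. The examples recalled above show that $k=1$ and $k=2$ occur with non-constant $\ell$. When $N=3$, \eqref{hull} just means that $\Om$ lies in a half-space.

\medskip

We now describe the proof. Write $x=(y,z)\in\RR^{N-1}\times\RR$ and let $\Om\subset\{z>0\}$. The bounded intervals $(a,b)$ in which the vertical line through $y$ meets $\Om$ will be called {\it chords}. Symmetry amounts to $a+b$ being constant. If $H$ is constant, we prove that
\begin{equation}
\label{ineq-SBT}
\int_{\RR^{N-1}}\sum_{\rm chords}\phi^2\,(T-a-b)_+\,\cD\,dy\le T^3\int_{\Ga\cap\{z<T\}}|\na\phi|^2\,dS_x
\end{equation}
for every $T>0$ and every cut-off function $\phi(y)$. The deficit $\cD\ge0$ vanishes only if the normals at the two ends of the chord are mirror images of each other. An inequality of the same form, for the chords of the level sets of $u$, holds in Serrin's problem.

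The underlying deformation slides each chord rigidly, at a speed determined by its midpoint. This is the idea of F.~Brock's continuous Steiner symmetrization \cite{Br}, which was applied to overdetermined problems in bounded domains in \cite{BH}. The midpoint of the first chord is also the Alexandrov function of \cite{KKS}. What matters here is that \eqref{ineq-SBT} is local and quadratic in $\na\phi$. A logarithmic cut-off, as in the Liouville theorem of \cite{BCN}, then gives symmetry whenever the relevant measure grows at most quadratically. This settles all our statements but the main one.

For a surface in a half-space of $\RR^3$ no such growth is available in advance: $\Om$ could contain a very large number of thin, almost horizontal layers. These behave like minimal surfaces, for which one uses barriers of catenoidal type (\cite{HM}, \cite{CKMR}). Such barriers alone are too weak when $H\neq0$, because of a volume term. We remove that term by taking the chords along the {\it gradient lines of the barrier}. Bending the lines destroys a sign at the places where a chord splits in two, and we restore it by a concave weight. The resulting inequality, Theorem \ref{thm:bent}, controls both the deficit and the number of layers.

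Section \ref{sec:ineq} contains the integral inequalities. Serrin's problem is treated in Section \ref{sec:serrin}. Section \ref{sec:SBT} deals with constant mean curvature: Subsection \ref{sub:quadratic} covers the cases of quadratic area growth, and Subsections \ref{sub:bent}--\ref{sub:half} prove the half-space theorem.

\section{Inequalities for Serrin's problem and the Soap Bubble Theorem}
\label{sec:ineq}

For a vector $v\in\RR^{N-1}\times\RR$, we denote by $v'$ its horizontal part and by $v^*$ its reflection in the horizontal hyperplane. By scaling, we shall assume that $R=1$ in Serrin's problem and $H=1$ in the Soap Bubble Theorem.

Both problems fit in the following setting. Let $D\subseteq\RR^d$ be open and denote by $(\eta,t)$ the points of $D\times\RR$. An open set $O\subset D\times(0,\infty)$ is {\it admissible} if its boundary $S$ relative to $D\times\RR$ is an embedded real analytic hypersurface, and $O$ lies locally on one side of $S$. A {\it chord} over $\eta$ is a bounded connected component $(a,b)$ of $\{t:(\eta,t)\in O\}$. It is {\it regular} if the vertical line is transversal to $S$ at both its ends. In that case the chord persists over nearby points, and $a$ and $b$ are analytic functions of $\eta$. By Sard's theorem, almost every vertical line is transversal to $S$.

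Given a map $B:S\to\RR^d$ of class $C^1$, we associate to each regular chord the locally defined vector field
\begin{equation}
\label{def-V}
V(\eta)=B(\eta,b(\eta))-B(\eta,a(\eta)).
\end{equation}
Under an integral sign, $\sum$ will denote the sum over all the chords over $\eta$.

\begin{lem}[Integration by parts over chords]
\label{lem:chords}
Let $O$ be admissible, and let $\psi\in C^1([0,\infty))$ be a convex function that vanishes on $[T,\infty)$. Suppose that, for each point $(\eta,m)\in S$ with $m\le T$ at which the outward normal has the form $(n,0)$, there is a number $\la\ge0$ such that
\begin{equation}
\label{fold}
[B(\eta,t)-B(\eta,m)]\cdot n\ge\la\,(m-t) \quad\mbox{whenever } (\eta,t)\in S \mbox{ and } t\le T.
\end{equation}

Then, for every Lipschitz function $\zeta\ge0$ with compact support in $D$, we have that
\begin{equation}
\label{chords}
-\int_D\sum\zeta\,\psi'(a+b)\,V\cdot\na(a+b)\,d\eta\le\int_D\sum\psi(a+b)\,\{V\cdot\na\zeta+\zeta\,\dv V\}\,d\eta,
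\end{equation}
and all the terms are absolutely integrable.
\end{lem}

\begin{proof}
By a partition of unity, we may suppose that $\zeta$ is supported in a small ball $U$ about a given point. No vertical line is contained in $S$, and hence, by analyticity, each of them meets $S$ in a discrete set. We can thus choose $T'>T$ and $U$ so that $\ol U\times\{T'\}$ does not meet $S$. Chords with $b\ge T$ do not contribute to \eqref{chords}, so we only consider the part of $S$ in $U\times[0,T')$.

The points of $S$ with horizontal normal form a nowhere dense analytic subset. Let $\Si\subset U$ be its projection. We use the following consequences of the stratification of subanalytic sets and maps (see \cite{BM}, \cite{DM}). The number of points of $S$ over a point of $U$ is bounded. Moreover, there is a relatively closed subanalytic set $\Si'\subset\Si$, of dimension at most $d-2$, such that near each point of $\Si\setminus\Si'$ the set $\Si$ is an analytic hypersurface, and the points with horizontal normal form finitely many disjoint analytic graphs $t=m$ over $\Si$. Along each graph, the order of contact $j\ge2$ of $S$ with the vertical lines is constant. Thus, if $\de$ is a signed distance from $\Si$, near such a graph $S$ has an equation
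\begin{equation}
\label{normal-form}
\de=(t-m)^j\,h,
\end{equation}
where $h$ is a non-vanishing analytic function on an open subset of $\Si\times\RR$.

Consider the bounded vector field
$$
Y=\sum\psi(a+b)\,V.
$$
It is of class $C^1$ in $U\setminus\Si$. The gradient of each summand is at most a constant times $\sqrt{1+|\na a|^2}+\sqrt{1+|\na b|^2}$, and the sum of these quantities is integrable, since $S$ has locally finite area. Inequality \eqref{chords} says that the distributional divergence of $Y$ does not exceed the pointwise one. The set $\Si'$ can be disregarded, since $Y$ is bounded and $\Si'$ can be cut off by functions whose gradients are arbitrarily small in $L^1$. By \eqref{normal-form}, $Y$ has continuous limits $Y^\pm$ on $\Si\setminus\Si'$ from the sides $\{\pm\de>0\}$. It is therefore enough to prove that
\begin{equation}
\label{jump}
(Y^+-Y^-)\cdot\na\de\le0 \quad\mbox{on } \Si\setminus\Si'.
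\end{equation}

Fix $\eta\in\Si\setminus\Si'$ and write $B_t=B(\eta,t)$. We pass from the limiting family of intervals on the negative side to that on the positive side by treating one point of tangency $m$ at a time. If $j$ is odd, an endpoint moves continuously through $m$, and nothing changes. If $j$ is even, two endpoints converge to $m$ from one side of $\Si$. If they bound a chord, its contribution to $Y$ tends to $\psi(2m)(B_m-B_m)=0$.

Otherwise they bound a gap, which opens on the side of $\Si$ into which the outward normal $n=\pm\na\de$ points. An interval $(a,b)$, with $a<m<b\le T'$, is then split into $(a,m)$ and $(m,b)$. For either sign of $n$, the resulting contribution to the left-hand side of \eqref{jump} is $-I$, where
$$
I=[\psi(a+m)-\psi(a+b)]\,(B_a-B_m)\cdot n+[\psi(a+b)-\psi(m+b)]\,(B_b-B_m)\cdot n.
$$
Both square brackets are non-negative, since $\psi$ is non-increasing. If $m>T$, they both vanish. If $m\le T<b$, the second term is absent and the first one is non-negative by \eqref{fold}. If $b\le T$, then \eqref{fold} gives that
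$$
I\ge\la\,(m-a)(b-m)\left\{\frac{\psi(a+m)-\psi(a+b)}{b-m}-\frac{\psi(a+b)-\psi(m+b)}{m-a}\right\},
$$
and the right-hand side is non-negative because $\psi$ is convex. This proves \eqref{jump}.
\end{proof}

We shall mostly take $\psi(t)=(T-t)_+^2$ and $\zeta=\phi^2$ with $\phi\ge0$. With the abbreviation
$$
\chi=(T-a-b)_+,
$$
inequality \eqref{chords} becomes
\begin{equation}
\label{chords2}
2\int\sum\phi^2\chi\,V\cdot\na(a+b)\,d\eta\le\int\sum\chi^2\,\{2\,\phi\,V\cdot\na\phi+\phi^2\dv V\}\,d\eta.
\end{equation}

By a {\it solution of Serrin's problem} we mean a connected open set $\Om\ne\RR^N$ of class $C^2$, together with a function $u\in C^2(\ol\Om)$ satisfying \eqref{serrin1}-\eqref{serrin2}. These regularity assumptions are only local. We set $w=-u$ in $\Om$ and $w=0$ elsewhere. If $\Om\subset\{z>0\}$, then the set
$$
O=\{((y,s),z):\ 0<s<w(y,z)\}
$$
is admissible over $D=\RR^{N-1}\times(0,\infty)$, since $w$ is analytic in $\Om$. For a regular chord of $O$ we put $\al=w_z(y,a)>0$, $\be=-w_z(y,b)>0$, and
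\begin{equation}
\label{deficit-serrin}
\cD_w=\frac12\left(\frac1\al+\frac1\be\right)|\na w(y,b)-\na w(y,a)^*|^2.
\end{equation}

\begin{thm}[Fundamental inequality for Serrin's problem]
\label{thm:ineq-serrin}
Let $(\Om,u)$ be a solution of Serrin's problem with $\Om\subset\{z>0\}$. For every $T>0$ and every Lipschitz function $\phi(y)\ge0$ with compact support, it holds that
\begin{equation}
\label{ineq-serrin}
\int_D\sum\phi^2\,\chi\,\cD_w\,dy\,ds\le2\,T^3\int_{\Om\cap\{z<T\}}w_z^2\,|\na\phi|^2\,dx.
\end{equation}
\end{thm}

\begin{proof}
We choose
$$
B=\left(\na_yw,\ \tfrac12|\na w|^2\right).
$$
If $w_z(y,m)=0$, the outward normal to $O$ is a positive multiple of $(n,0)$, where $n=(-\na_yw(y,m),1)$, and
$$
(B_t-B_m)\cdot n=\tfrac12\,|\na w(y,t)-\na w(y,m)|^2.
$$
Thus, \eqref{fold} holds with $\la=0$.

Let $p_a$ and $p_b$ be the values of $\na_yw$ at the ends of a chord. Differentiating the relations $w(y,a)=w(y,b)=s$ with respect to $(y,s)$ gives
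\begin{equation}
\label{grad-ab}
\na a=\frac{(-p_a,1)}{\al},\qquad\na b=\frac{(p_b,-1)}{\be}.
\end{equation}
Hence, at either end, the divergence of $B$ with respect to $(y,s)$ equals
$$
\De_yw-\frac{\na_yw\cdot\na_yw_z}{w_z}+\frac{\na w\cdot\na w_z}{w_z}=\De w=-N,
$$
so that $\dv V=0$. Also,
$$
V\cdot\na(a+b)=\frac{|p_b-p_a|^2+\be^2-\al^2}{2\al}+\frac{|p_b-p_a|^2+\al^2-\be^2}{2\be}=\cD_w.
$$

We apply \eqref{chords} with $\psi(t)=(T-t)_+^2$ and $\zeta=\phi(y)^2\te(s)$, where $\te$ increases linearly from $0$ to $1$ on $[\ve,2\ve]$ and is constant otherwise. No cut-off is needed for large $s$, since all the chords that contribute lie in the compact set $K=\operatorname{supp}\phi\times[0,T]$. Since $|p_b-p_a|^2\le2\al\,\cD_w$, we have that
$$
2\,\chi^2\phi\,|\na\phi|\,|p_b-p_a|\le\phi^2\chi\,\cD_w+2\,\chi^3\al\,|\na\phi|^2.
$$
The first term is absorbed by the left-hand side of \eqref{chords}. The second one is controlled by the right-hand side of \eqref{ineq-serrin}, by the change of variable $s=w(y,z)$.

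There remains the term containing $\te'$. It involves the last component of $V$, which tends to $0$ uniformly as $s\to0$, by \eqref{serrin2}. This term is therefore at most
$$
\frac{o(1)}{\ve}\int_{K\cap\{0<w<2\ve\}}|w_z|\,dx,
$$
and tends to $0$ with $\ve$, because the domain of integration has measure $O(\ve)$.
\end{proof}

By a {\it soap bubble} we mean a connected, properly embedded hypersurface $\Ga\subset\RR^N$ of class $C^2$, without boundary and not necessarily compact, with $H=1$. It is analytic and separates $\RR^N$ into two domains. We call $\Om$ the one whose outward normal satisfies $\dv_\Ga\nu=N-1$. Then
\begin{equation}
\label{variation}
\int_\Ga\dv_\Ga Z\,dS_x=(N-1)\int_\Om\dv Z\,dx
\end{equation}
for every Lipschitz vector field $Z$ on $\ol\Om$ with compact support. Comparing mean curvatures at a point of contact shows that $\Om$ contains no ball of radius larger than $1$. Hence, a half-space that contains $\Ga$ also contains $\Om$, and the two sets have the same closed convex hull.

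If $\Om\subset\{z>0\}$, then $\Om$ is admissible over $\RR^{N-1}$. For a regular chord, we denote by $\nu_a$ and $\nu_b$ the normals at its ends and set
\begin{equation}
\label{deficit-SBT}
\cD=\frac12\left(\sqrt{1+|\na a|^2}+\sqrt{1+|\na b|^2}\right)|\nu_b-\nu_a^*|^2.
\end{equation}

\begin{thm}[Fundamental inequality for the Soap Bubble Theorem]
\label{thm:ineq-SBT}
Let $\Ga$ be a soap bubble with $\Om\subset\{z>0\}$. Then \eqref{ineq-SBT} holds for every $T>0$ and every Lipschitz function $\phi(y)\ge0$ with compact support.
\end{thm}

\begin{proof}
We choose $B=-\nu'$. Condition \eqref{fold} holds with $\la=0$, since its left-hand side is $1-\nu_t\cdot\nu_m$. We have that
$$
V=\frac{\na a}{\sqrt{1+|\na a|^2}}+\frac{\na b}{\sqrt{1+|\na b|^2}},\qquad \dv V=(N-1)(H_a-H_b)=0,
$$
and a direct computation gives $V\cdot\na(a+b)=\cD\ge|V|^2$. We insert the bound
$$
2\,\chi^2\phi\,|\na\phi|\,|V|\le\phi^2\chi\,\cD+\chi^3|\na\phi|^2
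$$
in \eqref{chords2}, and conclude by the area formula.
\end{proof}

\begin{rem}[On stability]{\rm
Like the identities of \cite{MP}, these computations also give information when $H$ is not constant. Let $\Om$ be a bounded analytic domain with diameter $d_\Om$, and let $\hat x$ be the other end of the chord that has an end at $x\in\Ga$. Place $\Om$ in $\{0<z<d_\Om\}$ and let $\psi$ approach $(2d_\Om-t)_+$ in \eqref{chords}. Then, for any constant $H_0$,
$$
\int_\Ga|\nu(\hat x)-\nu(x)^*|^2\,dS_x\le4\,(N-1)\,d_\Om\int_\Ga|H-H_0|\,dS_x.
$$
}
\end{rem}

\section{Symmetry for Serrin's overdetermined problem}
\label{sec:serrin}

\subsection{Some estimates for the torsion function}

In order to use \eqref{ineq-serrin}, we need a bound for $\na w$, and we need to know that chords exist.

\begin{lem}
\label{lem:bounds}
For any solution of Serrin's problem, $w$ and $|\na w|$ are bounded by $N\,2^{N-1}$.
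\end{lem}

\begin{proof}
Let $B_r(x_0)\subset\Om$ be a ball that touches $\Ga$ at a point $p$. The function $h=w-(r^2-|x-x_0|^2)/2$ is harmonic and non-negative in that ball. It vanishes at $p$, where its inner normal derivative is $1-r$. Thus, $r\le1$, and Harnack's inequality gives that $h(x_0)\le2^{N-1}r$. It follows that $|\na w(x_0)|=|\na h(x_0)|\le Nh(x_0)/r\le N\,2^{N-1}$. The bound for $w$ is a consequence of this one, since $r\le1$.
\end{proof}

The next lemma is related to the theorem of M.~Eichmair and T.~Koerber \cite{EK} that weakly stable solutions of Serrin's problem are balls. We give a direct proof.

\begin{lem}[No monotone solutions]
\label{lem:monotone}
If $(\Om,u)$ is a solution of Serrin's problem with $\Om\subset\{z>0\}$, then $w_z$ is negative somewhere.
\end{lem}

\begin{proof}
Set $v=(\na w,\sqrt\ve\,w)$ and $U=|v|$, so that $U>0$ on $\ol\Om$. We claim that $\De U\ge\ve\,U$ in $\Om$, if $\ve>0$ is small. In fact,
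$$
U\De U=\sum_{i=1}^N\left\{|\pa_iv|^2-(\pa_iU)^2\right\}-\ve Nw,
$$
and the $i$-th summand is the squared length of the component of $\pa_iv$ orthogonal to $v$. At a given point, choose the axes so that $\na w=|\na w|\,e_1$, and set $\tau=\sum_{i\ge2}w_{ii}$. The summands with $i\ge2$ are at least $w_{ii}^2$, and the first one is at least $\ve\,(|\na w|^2-w\,w_{11})^2/U^2$. Therefore,
$$
U\De U\ge\frac{\tau^2}{N-1}+\ve\,\frac{(|\na w|^2+Nw+\tau w)^2}{U^2}-\ve Nw.
$$
If $|\tau|\ge N/4$, the claim follows from Lemma \ref{lem:bounds}. Otherwise, set $A=|\na w|^2+Nw/4$. For small $\ve$ we have that $U^2\le A$, and hence
$$
U\De U\ge\ve\,(A+Nw/2)^2/A-\ve Nw\ge\ve A\ge\ve\,U^2.
$$

By differentiating $|\na w|^2=1$ along $\Ga$, we find that $\na^2w\,\nu=w_{\nu\nu}\,\nu$. Thus, $U$ and $w_z$ satisfy the same boundary condition:
$$
\pa_\nu U=-w_{\nu\nu}\,U,\qquad\pa_\nu w_z=-w_{\nu\nu}\,w_z\quad\mbox{on }\Ga.
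$$
Suppose that $w_z\ge0$. Since $w_z$ is harmonic and not identically zero, the strong maximum principle and Hopf's lemma give that $w_z>0$ on $\ol\Om$. The quotient $\Theta=U/w_z$ then satisfies $\dv(w_z^2\na\Theta)\ge\ve\,w_z^2\,\Theta$ in $\Om$ and $\Theta_\nu=0$ on $\Ga$. Testing with $\Theta\,\phi^2$, we get
$$
\ve\int_\Om U^2\phi^2\,dx\le\int_\Om U^2|\na\phi|^2\,dx
$$
for every Lipschitz function $\phi$ with compact support in $\RR^N$. Since $U$ is bounded, we may take $\phi=e^{-\sqrt\ve\,|x|/2}$ by approximation, and this gives a contradiction.
\end{proof}

\subsection{Symmetry for Serrin's problem}

We shall use the standard logarithmic cut-off
$$
\phi_r(y)=\min\{1,\,(2-\log|y|/\log r)_+\},\qquad r\ge2.
$$
It equals $1$ for $|y|\le r$. If a Radon measure assigns mass $O(r^2)$ to $\{|y|<r\}$, then the integral of $|\na\phi_r|^2$ with respect to it is $O(1/\log r)$.

\begin{prop}[Symmetry in one direction]
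\label{prop:serrin}
Let $(\Om,u)$ be a solution of Serrin's problem with $\Om\subset\{z>0\}$. Suppose that, for each $T>0$, the volume of $\Om\cap\{z<T,\ |y|<r\}$ is $O(r^2)$ as $r\to\infty$.

Then, for some $c>0$, $w(y,z)$ is a non-increasing function of $|z-c|$ for every $y$.
\end{prop}

\begin{proof}
By \eqref{ineq-serrin} with $\phi=\phi_r$ and Lemma \ref{lem:bounds}, $\cD_w=0$ for all regular chords. By \eqref{deficit-serrin} and \eqref{grad-ab}, $a+b$ is then locally constant. Regular chords exist by Lemma \ref{lem:monotone} and Sard's theorem, since every point at which $w_z<0$ is the upper end of a chord.

Fix a regular chord and let $c$ be its midpoint. Then $w$ agrees with $\tilde w(y,z)=w(y,2c-z)$ on an open subset of $\Om$. By analyticity, they agree on a connected component $\Om'$ of $\Om\cap\{\tilde w>0\}$. Both functions are continuous, so that $\Om'$ is closed in $\Om$, and hence $\Om'=\Om$. It follows that $w=\tilde w$ everywhere.

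In particular, $\Om$ lies in a slab. It cannot have two horizontal hyperplanes of symmetry, so that all regular chords have midpoint $c$. Thus, for almost every $(y,s)$, the set $\{z:w(y,z)>s\}$ is either empty or an interval centered at $c$. The conclusion follows by continuity.
\end{proof}

\begin{thm}[Serrin's theorem for unbounded domains]
\label{thm:serrin}
Let $(\Om,u)$ be a solution of Serrin's problem in $\RR^N$, $N\ge3$, that satisfies \eqref{hull}.

Then, after a rigid motion, \eqref{form} holds, and $u$ depends only on $x_1$ and $|x_2|$ and is non-decreasing in $|x_2|$.
\end{thm}

\begin{proof}
The closed convex hull of $\Om$ has the form $\RR^k\times\cC$, where $k\le2$ and $\cC\subset\RR^{N-k}$ is a closed convex set that contains no lines. Hence, there is a unit vector $e\in\RR^{N-k}$ such that $z=x_2\cdot e$ has compact sublevel sets in $\cC$. After a translation, Proposition \ref{prop:serrin} applies in the direction $e$. It shows that $z$ is bounded on $\cC$, so that $\cC$ is compact.

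The proposition now applies in every direction of $\RR^{N-k}$. All the resulting hyperplanes of symmetry pass through the barycenter of $\cC$, and the conclusion follows by taking that point as the origin.
\end{proof}

\begin{rem}{\rm
(i) The condition $u<0$, which is automatic in bounded domains, cannot be dropped: consider $u=Nz^2/2-z$ in $\{z>0\}$.

(ii) Proposition \ref{prop:serrin} also applies to every solution contained in a half-plane of $\RR^2$.
}
\end{rem}

\section{The half-space theorem for soap bubbles}
\label{sec:SBT}

\subsection{Soap bubbles with quadratic area growth}
\label{sub:quadratic}

We first record how symmetry follows from the vanishing of the deficit.

\begin{lem}
\label{lem:bigraph}
Let $\Ga$ be a soap bubble with $\Om\subset\{z>0\}$, and suppose that $\na(a+b)=0$ for all regular chords. Then
\begin{equation}
\label{bigraph}
\Om=\{(y,z):\ |z-c|<\ell(y)\}
\end{equation}
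for some $c>0$ and some function $\ell$ with $0\le\ell\le c$. This holds, in particular, if for each $T>0$ the area of $\Ga\cap\{z<T,\ |y|<r\}$ is $O(r^2)$.
\end{lem}

\begin{proof}
We show that regular chords exist. If not, the last component $\nu_N$ of the normal is non-positive on $\Ga$. It is not identically zero, and solves $\De_\Ga\nu_N+|\na_\Ga\nu|^2\nu_N=0$, so that $\nu_N<0$. Hence, $\Om$ is the epigraph of a smooth function on an open set. Extend $\nu$ to $\Om$ so that it is constant on vertical lines. Then $\dv\nu=N-1$, and the divergence theorem in $\Om\cap B_r$ shows that $\Ga\cap B_r$ has area $O(r^N)$. On the other hand, testing the equation for $\nu_N$ with $\phi^2/\nu_N$ gives that
$$
(N-1)\int_\Ga\phi^2\,dS_x\le\int_\Ga|\na_\Ga\nu|^2\phi^2\,dS_x\le\int_\Ga|\na_\Ga\phi|^2\,dS_x.
$$
The area bound allows us to take $\phi=e^{-|x|/2}$, and this is a contradiction.

Let $c$ be the midpoint of a regular chord. Then $\Ga$ and its reflection in $\{z=c\}$ have an open piece in common. Both are connected, properly embedded and analytic, and hence they coincide. Thus, $\Om$ is symmetric and lies in a slab. As before, all regular chords have the same midpoint, so that almost every vertical line meets $\Om$ in an interval centered at $c$, or not at all. Since $\Om$ is the interior of $\ol\Om$, the same is true for every vertical line.

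The last assertion follows from \eqref{ineq-SBT} with $\phi=\phi_r$.
\end{proof}

The required growth is automatic if the soap bubble is confined in at least two directions.

\begin{lem}
\label{lem:codim2}
Let $\Ga$ be a soap bubble with $\Om\subset\RR^k\times\cC$, where $k\le2$, $N-k\ge2$, and $\cC$ is closed and convex. Let $e\in\RR^{N-k}$ be a unit vector such that $z=x_2\cdot e$ is non-negative and has compact sublevel sets in $\cC$.

Then, for each $T>0$, the area of $\Ga\cap\{z<T,\ |x_1-p|<1\}$ is bounded independently of $p\in\RR^k$.
\end{lem}

\begin{proof}
Choose $\de\in(0,1)$ such that $\de\,|x_2|^2\le1$ on $\cC\cap\{z\le T+4\}$, and set
$$
f=z-\de\,|x_2|^2+\frac\de4\,|x_1-p|^2.
$$
Then $\dv_\Ga\na f\le-2\de\,(N-k-1)+\de k/2\le-\de$. Define $Z=(T+2-f)_+\na f$ for $z<T+4$, and $Z=0$ otherwise. On $\ol\Om$, this field vanishes for $z\ge T+3$, and both its Lipschitz constant and the size of its support are bounded independently of $p$. We have that $\dv_\Ga Z\le0$ on $\Ga$, and $\dv_\Ga Z\le-\de$ on the set under consideration. We conclude by \eqref{variation}.
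\end{proof}

\subsection{An inequality along bent chords}
\label{sub:bent}

From now on, and until the end of the proof of Theorem \ref{thm:half-space}, $\Ga$ is a soap bubble in $\RR^3$ with $\Om\subset\{z>0\}$. We set
$$
\jb y=\sqrt{1+|y|^2},\qquad\Ga(h,r)=\Ga\cap\{z<h,\ \jb y<r\},\qquad E=|\nu'|^2+\jb y^{-2}.
$$

For $0<\si<1$, a {\it $\si$-profile} is an analytic function $\ga$ on $[0,\infty)$ such that
$$
\ga(0)=0,\quad\ga(\infty)=\infty,\quad0<-\ga''\le\ga'\le\si,\quad|\ga'''|\le-2\,\ga''.
$$
Writing $\rho=\log\jb y$, we associate to it the functions
$$
G(y)=\ga(\rho),\quad f(y,z)=z+G(y),\quad\ka(y)=\frac{\ga'(\rho)}{\jb y^2},\quad\om(y)=-\frac{\ga''(\rho)}{\jb y^2}.
$$
With an absolute constant $C$, we have that
\begin{equation}
\label{derivatives}
|\na^iG|\le C\,\ka\,\jb y^{2-i}\quad(i=1,2,3),\qquad|\na\log\ka|+|\na\log\om|\le C\,\jb y^{-1}.
\end{equation}
Since $|\na\rho|^2=\jb y^{-2}-\jb y^{-4}$ and $\De\rho=2\,\jb y^{-4}$, we also have that $\De G\le-\om+3\,\ka\,\jb y^{-2}$, and hence
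\begin{equation}
\label{barrier}
\dv_\Ga\na f=\De G-\nu'\cdot\na^2G\,\nu'\le-\om+C\,\ka\,E.
\end{equation}

Let $\varphi_z$ be the flow of $\na G$ in $\RR^2$. The integral curves of $\na f=(\na G,1)$ are the {\it bent lines} $z\mapsto(\varphi_z(\eta),z)$, $\eta\in\RR^2$. Along them $df/dz=|\na f|^2\ge1$, so that
$$
\eta=\varphi_{-z}(y),\qquad t=f(y,z)
$$
are global analytic coordinates on $\RR^3$. In these coordinates, $\Om$ is an admissible subset of $\{t>G(\eta)\}$. We call its chords $(a,b)$ {\it bent chords}, denote by $n_T(\eta)$ the number of those over $\eta$ for which $a+b<T$, and set
$$
\cQ=\frac{|\na(a+b)|^2}{(1+|\na a|+|\na b|)^3}.
$$
Notice that $n_T(\eta)=0$ if $2\,G(\eta)\ge T$. The errors caused by bending will be measured by
$$
\cE_T(r)=\int_{\{\jb y<2r\}}\ka\,dy+\int_{\Ga(T,2r)}\ka\,E\,dS_x.
$$

\begin{thm}[Fundamental inequality for bent chords]
\label{thm:bent}
For each $T>0$ there are positive constants $\si_T$ and $C$, depending only on $T$, with the following property. Let $\ga$ be a $\si$-profile with $\si\le\si_T$. Let $\phi:\RR^2\to[0,1]$ be $1$-Lipschitz, and let $r\ge1$ be such that, whenever $\jb\eta\ge r$, either $\phi(\eta)=0$ or $2\,G(\eta)\ge T$.

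Then, summing over bent chords, we have that
\begin{equation}
\label{ineq-bent}
\int_{\RR^2}\sum\phi^2\,\{\chi\,\cQ+\chi^2\,\om(\eta)\}\,d\eta\le C\int_{\RR^2}n_T\,|\na\phi|^2\,d\eta+C\,\cE_T(r).
\end{equation}
\end{thm}

\begin{proof}
Points of $\ol\Om$ with $t\le T$ lie in the slab $\{0\le z\le T\}$, and all our estimates refer to that slab. The constants $C$ depend only on $T$, and $\si$ is assumed to be small in terms of $T$.

{\it Step 1: the coordinates.} Let $J=\det\na\varphi_z(\eta)$, and let $P$ be the $2\times3$ Jacobian matrix of the map $x\mapsto\eta$. Then
$$
P=(\na\varphi_z(\eta))^{-1}\,\big[\,I\ \big|\ {-\na G(y)}\,\big],\qquad P\,\na f=0.
$$
Denote by a dot the derivative with respect to $z$ along a bent line. We have that $\dot y=\na G$, $(\na\varphi_z)^{\displaystyle\cdot}=\na^2G\,\na\varphi_z$, and $\dot t=|\na f|^2$. Thus, \eqref{derivatives} gives that
\begin{equation}
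\label{coordinates}
\begin{aligned}
&|y-\eta|+\big|P-[\,I\,|\,0\,]\big|+|J-1|+|\dot t-1|\le C\si,\\
&|\dot P|+|\ddot P|+|\dot J|+|\ddot J|+|\ddot t|\le C\ka.
\end{aligned}
\end{equation}
In particular, the values of $\ka$, $\om$ and $\jb{\cdot}$ at $y$ and at $\eta$ differ by a factor of at most $2$.

{\it Step 2: the weight.} For a constant $\La\ge1$ to be chosen, we set
$$
q=1+\La\,\ka(\eta)\,(1-e^{-z}),\qquad Z=q\,\na f,\qquad B=-q\,J\,P\nu.
$$
We verify \eqref{fold}. Suppose that, in the coordinates $(\eta,t)$, the outward unit normal at a point $(\eta,m)$ is $(n,0)$. This means that $\nu=P^{\rm T}n/|P^{\rm T}n|$ at that point. Along the corresponding bent line, consider the function
$$
g=q\,J\,|P^{\rm T}n|.
$$
At all the points of $\Ga$ on that line we have that $-B\cdot n\le g$, with equality for $t=m$. If $\La\si\le1$, then \eqref{coordinates} gives that
$$
\dot g\ge\left(\tfrac12\,\La\,e^{-T}-C\right)\ka(\eta),\qquad
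\dot t^{\,2}\,\frac{d^2g}{dt^2}=\ddot g-\dot g\,\frac{\ddot t}{\dot t}\le-\left(\tfrac12\,\La\,e^{-T}-C\right)\ka(\eta),
$$
with $C$ independent of $\La$. We fix $\La$, depending only on $T$, so that the expression in parentheses is positive, and decrease $\si_T$ accordingly. Then $g$ is an increasing and concave function of $t$, and hence
$$
(B_t-B_m)\cdot n\ge g(m)-g(t)\ge g'(m)\,(m-t).
$$
This is \eqref{fold}. Therefore, \eqref{chords2} holds with the field $V$ defined by \eqref{def-V}. The support of $\phi$ need not be compact, since $\chi$ vanishes for $\eta$ outside a compact set.

{\it Step 3: the divergence of $V$.} Near each end of a regular bent chord, $\eta$ is a chart for $\Ga$. In the coordinates $(\eta,z)$ we have that $\na f=\pa_z$ and $dx=J\,d\eta\,dz$. Hence,
$$
dS_x=F\,d\eta,\qquad\mbox{where}\quad F=J/|\na f\cdot\nu|.
$$
Clearly $F\ge1/2$. Moreover, $F\le C$ if $|\nu'|\le1/2$, while $E\ge1/4$ otherwise, so that
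\begin{equation}
\label{bound-F}
F\le C\,(1+EF).
\end{equation}
For a bent chord with $a+b<T$ we set
$$
\cR=\ka(\eta)\,\{(b-a)+(EF)_a+(EF)_b\},
$$
where subscripts denote evaluation at the two ends.

Let $Z^\top=Z-(Z\cdot\nu)\,\nu$. Since $PZ=0$, the components of $Z^\top$ in the chart $\eta$ are $PZ^\top=-(Z\cdot\nu)\,P\nu$. Thus, $F\,PZ^\top$ equals $B$ at the upper end and $-B$ at the lower end. We also have that
$$
\dv_\eta(F\,PZ^\top)=F\dv_\Ga Z^\top=F\,(\dv_\Ga Z-2\,Z\cdot\nu),
$$
because $H=1$. Consequently,
$$
\dv V=(F\dv_\Ga Z)_a+(F\dv_\Ga Z)_b-2\,\{(qJ)_b-(qJ)_a\}.
$$
The last term is at most $C\ka\,(b-a)$ in absolute value. Next, $|\na_\Ga z|=|\nu'|$, so that $|\na_\Ga f|\le C\sqrt E$ and, by \eqref{derivatives}, $|\na_\Ga q|\le C\ka\sqrt E$. Hence, by \eqref{barrier},
$$
\dv_\Ga Z=q\,\dv_\Ga\na f+\na_\Ga q\cdot\na_\Ga f\le-\om+C\ka E.
$$
We conclude that
\begin{equation}
\label{bent-div}
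\dv V\le-\tfrac12\,\om(\eta)+C\,\cR.
\end{equation}

{\it Step 4: the deficit.} For $p\in\RR^2$, define
$$
L(x,p)=q\,J\,\sqrt{|\na f|^2+|P^{\rm T}p|^2}.
$$
This function is even in $p$ and, by \eqref{coordinates}, satisfies
\begin{equation}
\label{bounds-L}
C^{-1}(1+|p|)^{-3}\,I\le\na_p^2L\le2\,I,\qquad|\na_p\dot L|\le C\ka,
\end{equation}
uniformly in $p$.

Let $x_a,x_b\in\Ga$ be the ends of the bent chord. At $x_b$ the normal is a positive multiple of $\na f-P^{\rm T}\na b$, and at $x_a$ it is a negative multiple of $\na f-P^{\rm T}\na a$. Since $P\,\na f=0$, we obtain that $|\na a|\le CF_a$, $|\na b|\le CF_b$, and
$$
V=\na_pL(x_b,\na b)+\na_pL(x_a,\na a).
$$
We freeze the coefficients at $x_a$, and set
$$
V_0=\na_pL(x_a,\na b)-\na_pL(x_a,-\na a),\qquad\cD_0=V_0\cdot\na(a+b).
$$
Then $V_0=M\,\na(a+b)$, where $M$ is the average of $\na^2_pL(x_a,\cdot)$ on the segment from $-\na a$ to $\na b$. Thus, \eqref{bounds-L} gives that
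$$
\cD_0\ge C^{-1}\cQ,\qquad\cD_0\ge\tfrac12\,|V_0|^2,\qquad|V-V_0|\le C\ka\,(b-a).
$$
By \eqref{bound-F}, $\ka\,(b-a)(|\na a|+|\na b|)\le C\,\cR$. Therefore,
\begin{equation}
\label{bent-deficit}
V\cdot\na(a+b)\ge\cD_0-C\,\cR,\qquad|V|\le\sqrt{2\,\cD_0}+C\,\cR.
\end{equation}

{\it Step 5: conclusion.} We insert \eqref{bent-div} and \eqref{bent-deficit} in \eqref{chords2}, and use that
$$
2\,\chi^2\phi\,|\na\phi|\sqrt{2\,\cD_0}\le\phi^2\chi\,\cD_0+2\,\chi^3|\na\phi|^2.
$$
We obtain that
$$
\int\sum\phi^2\left\{\chi\,\cD_0+\tfrac12\,\chi^2\om\right\}d\eta\le2\,T^3\!\int n_T\,|\na\phi|^2d\eta+C\int_{\{\jb\eta<r\}}\ \sum_{a+b<T}\cR\,d\eta.
$$
The chords in the last sum are disjoint subintervals of $[0,T]$, and $F\,d\eta=dS_x$. Hence, the last integral is at most $C\,\cE_T(r)$.
\end{proof}

\subsection{Area estimates}
\label{sub:area}

We now estimate $\cE_T$. From here on, constants may depend on $\Ga$ and on the heights $h$ and $T$, but not on $r$ or on the profile.

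\begin{lem}
\label{lem:error}
Let $\be\ge4$, and suppose that $|\Ga(h,r)|=O(r^\be)$ for each $h>0$. Then, for each $T>0$, every $\si$-profile, and every $r\ge1$, we have that
\begin{equation}
\label{error}
\int_{\Ga(T,r)}E\,dS_x\le C\,r^{\be-2}\quad\mbox{and}\quad\cE_T(r)\le C\,r^{\be-4}\,\{\ga(\log r)+\si\}.
\end{equation}
\end{lem}

\begin{proof}
We use \eqref{variation} with $Z=\phi(y)^2\,(T+1-z)_+^2\,e_3$, where $\phi=1$ for $|y|\le r$, $\phi=0$ for $|y|\ge2r$, and $|\na\phi|\le1/r$. Since
$$
\dv_\Ga Z\le-\phi^2\,(T+1-z)_+\,|\nu'|^2+(T+1-z)_+^3\,|\na\phi|^2,
$$
we get that
$$
\int_{\Ga(T,r)}|\nu'|^2\,dS_x\le C\,r^2+C\,r^{-2}\,|\Ga(T+1,3r)|\le C\,r^{\be-2}.
$$
The same bound holds for the integral of $\jb y^{-2}$, by summation over the shells $\{e^i\le\jb y<e^{i+1}\}$, $i=0,1,\dots$ This proves the first inequality.

On the $i$-th shell, $\ka\le\ga'(i)\,e^{-2i}$, so that its contribution to $\cE_T(r)$ is at most $C\,\ga'(i)\,e^{(\be-4)i}$. Since $\ga$ is concave, the sum of the numbers $\ga'(i)$ with $i\le\log2r$ is at most $\ga(\log r)+2\si$. The second inequality follows.
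\end{proof}

The exponent that we need is thus $\be=4$. We reach it in two steps: the barrier alone gives $\be=5$, and Theorem \ref{thm:bent} improves it.

\begin{prop}
\label{prop:area}
For each $h>0$, we have that $|\Ga(h,r)|=O(r^4)$ as $r\to\infty$.
\end{prop}

\begin{proof}
For large $r$, consider the profile
$$
\ga(\rho)=\ve\,(\rho+1-e^{-\rho/2}),
$$
with $\ve$ chosen so that $\ga(\log r)=10\,(h+1)$. Then $\ve$ is comparable to $1/\log r$, $\ga$ is a $2\ve$-profile, and
$$
\ka\le2\,\ve\,\jb y^{-2},\qquad\om=\tfrac14\,\ve\,\jb y^{-5/2}.
$$
Set $T_1=11\,(h+1)$ and define $r_1$ by $\ga(\log r_1)=T_1$. Then $r_1\le C\,r^{11/10}$.

{\it Step 1: $|\Ga(h,r)|=O(r^5)$.} Let $Z=(T_1-f)_+\na f$. On $\ol\Om$, this field vanishes outside $\{z<T_1,\ \jb y<r_1\}$, and its divergence is bounded. Since $E\le2\,|\na_\Ga f|^2+C\jb y^{-2}$, for large $r$ we infer from \eqref{barrier} that, on $\Ga\cap\{f<T_1\}$,
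$$
\dv_\Ga Z=-|\na_\Ga f|^2+(T_1-f)\,\dv_\Ga\na f\le(T_1-f)\,(-\om+C\,\ve\,\jb y^{-4}).
$$
The last factor is at most $-\om/2$ for $\jb y\ge r_0$, where $r_0$ does not depend on $r$. The set $\Ga(T_1,r_0)$ has finite area, because $\Ga$ is properly embedded. Hence, \eqref{variation} gives that
$$
\int_\Ga(T_1-f)_+\,\om\,dS_x\le C\,r_1^2.
$$
On $\Ga(h,r)$ we have that $T_1-f\ge1$. Thus, $|\Ga(h,r)|\le C\,r_1^2\,r^{5/2}\log r\le C\,r^5$.

{\it Step 2: $|\Ga(h,r)|=O(r^4)$.} Step 1 holds for all heights, so that Lemma \ref{lem:error} applies with $\be=5$. Set $T=2h+20\,(h+1)$, so that $T+1\le2\,T_1$. We apply Theorem \ref{thm:bent} with $T+1$ in place of $T$, $\phi=1$, and radius $r_1$. We obtain that
$$
\int_{\RR^2}n_T\,\om\,d\eta\le C\,\cE_{T+1}(r_1)\le C\,r_1,
$$
and hence
$$
\int_{\{\jb\eta<2r\}}n_T\,d\eta\le C\,r_1\,r^{5/2}\log r\le C\,r^4.
$$

On $\Ga(h,r)$ we have that $t<T/2$ and $\jb\eta<2r$. On almost every bent line, the points of $\Ga$ with $t<T/2$ are, with at most one exception, ends of bent chords with $a+b<T$. Their number is thus at most $2\,n_T+1$. Since $F\le C$ where $|\nu'|\le1/2$, we conclude that
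$$
|\Ga(h,r)|\le C\int_{\{\jb\eta<2r\}}(2\,n_T+1)\,d\eta+4\int_{\Ga(h,r)}E\,dS_x\le C\,r^4.\qedhere
$$
\end{proof}

\subsection{Symmetry for soap bubbles}
\label{sub:half}

\begin{thm}[Half-space theorem]
\label{thm:half-space}
Let $\Ga$ be a connected, properly embedded surface in $\RR^3$ with constant non-zero mean curvature. Suppose that $\Ga\subset\{z\ge0\}$.

Then $\Ga$ is symmetric about a plane $\{z=c\}$, lies in the slab $\{0\le z\le2c\}$, and bounds a domain of the form \eqref{bigraph}. Each of the two parts of $\Ga\setminus\{z=c\}$ is a graph over that plane.
\end{thm}

\begin{proof}
Fix $T>0$. For small $\si>0$, consider the $\si$-profile
$$
\ga(\rho)=\si\,\log(1+\rho).
$$
It satisfies $(\ga')^2=-\si\,\ga''$, and hence $|\na G|^2\le\si\,\om$. By Proposition \ref{prop:area} and Lemma \ref{lem:error}, we have that
$$
\cE_T(r)\le\cE_{T+1}(r)\le C\,\{\ga(\log r)+\si\}\quad\mbox{for all } r\ge1.
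$$

We apply Theorem \ref{thm:bent} twice, to the same bent chords. First, we take $T+1$ in place of $T$, $\phi=1$, and $r$ such that $2\,\ga(\log r)=T+1$. This gives
$$
\int_{\RR^2}n_T\,\om\,d\eta\le C,
$$
with $C$ independent of $\si$. Next, we take $\te=\si^{1/3}$, $\phi=(1-G/\te)_+$, and $r$ such that $\ga(\log r)=\te$. Since $|\na\phi|^2\le\te\,\om$, we obtain that
\begin{equation}
\label{final}
\int_{\RR^2}\sum\phi^2\,\chi\,\cQ\,d\eta\le C\,\te\int_{\RR^2}n_T\,\om\,d\eta+C\,(\te+\si)\le C\,\si^{1/3}.
\end{equation}

Now let $\si\to0$. On compact sets, $\phi$ converges uniformly to $1$, and the coordinates $(\eta,t)$ converge smoothly to $(y,z)$. Consider a regular vertical chord over a point $y_0$, with $a+b<T$. By transversality, for small $\si$ it gives rise to bent chords over a fixed neighborhood of $y_0$, whose ends converge in $C^1$ to those of the vertical chords. By \eqref{final}, $\na(a+b)=0$ near $y_0$ for the vertical chords. Since $T$ is arbitrary, Lemma \ref{lem:bigraph} gives \eqref{bigraph}.

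Finally, by \eqref{bigraph}, $\nu_3\ge0$ on $\Ga\cap\{z>c\}$. It cannot vanish on an open set, by analyticity, and hence it is positive there by the strong maximum principle. Thus, $\Ga\cap\{z>c\}$ is a graph.
\end{proof}

\begin{thm}[Soap Bubble Theorem for unbounded hypersurfaces]
\label{thm:SBT}
Let $\Ga\subset\RR^N$, $N\ge3$, be a connected, properly embedded hypersurface with constant non-zero mean curvature, whose closed convex hull contains no three-dimensional affine subspace.

Then, after a rigid motion, $\Ga$ bounds a domain of the form \eqref{form}.
\end{thm}

\begin{proof}
Write the closed convex hull as $\RR^k\times\cC$, where $k\le2$ and $\cC$ contains no lines. Let $e\in\RR^{N-k}$ be a unit vector such that $x_2\cdot e$ has compact sublevel sets in $\cC$. Then \eqref{bigraph} holds in the direction $e$. This follows from Lemmas \ref{lem:bigraph} and \ref{lem:codim2} if $N-k\ge2$, and from Theorem \ref{thm:half-space} in the only other case, $N=3$ and $k=2$. We conclude as in the proof of Theorem \ref{thm:serrin}.
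\end{proof}

In $\RR^3$, we obtain the counterpart for $H\ne0$ of the classification of convex hulls of minimal surfaces given in \cite{HM}.

\begin{cor}[Convex hulls]
Let $\Ga\subset\RR^3$ be a connected, properly embedded surface with constant non-zero mean curvature. Then its closed convex hull is one of the following:
\begin{enumerate}[(i)]
\item a ball, and then $\Ga$ is a sphere;
\item a solid circular cylinder, and then $\Ga$ is a cylinder or an unduloid;
\item a slab, and then $\Ga$ is a symmetric bigraph over its middle plane;
\item the whole space.
\end{enumerate}
In particular, spheres, cylinders and unduloids are the only such surfaces contained in the intersection of two non-parallel half-spaces.
\end{cor}

\begin{proof}
Cases (i)--(iii) correspond to $k=0,1,2$ in Theorem \ref{thm:SBT}. For $k=1$, $\Ga$ is an embedded non-compact surface of revolution, and Delaunay's classification applies.
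\end{proof}

\begin{rem}[On the assumption \eqref{hull}]{\rm
The restriction $k\le2$ enters through the logarithmic cut-offs. We do not know whether every soap bubble, or every solution of Serrin's problem, contained in a half-space of $\RR^N$ has a hyperplane of symmetry when $N\ge4$.
}
\end{rem}

\end{document}
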